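\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\trop}{\mathrm{trop}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diag}{diag}

\title{\bf Initial Conditions and Stokes Data of the $(q,p)$ String Equation:\\ a Hubbard--Masur Theorem in Every Rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For coprime $q,p\geq 2$, the Riemann--Hilbert map sends the initial conditions of the $(q,p)$ string equation to its Stokes manifold, a cluster variety of dimension $2g=(p-1)(q-1)$. We prove that, at exponential order, this map is a homeomorphism from the space $\CC^g$ of spectral curves, singular ones included, onto the space $\RR^{2g}$ of tropical points of the Stokes manifold. On a dense open set it is given by real parts of periods. For $q=2$ this is the Hubbard--Masur theorem for polynomial quadratic differentials. In higher rank it establishes, for these equations, the expected identification of the Hitchin base with the Fock--Goncharov space of higher laminations. It also extends the Whitham flow of the string equation through all degenerations of the curve, as a flow by homeomorphisms.
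\end{abstract}

\tableofcontents

\section{Introduction.}
This paper concerns the $(q,p)$ \textit{string equation}
\begin{equation}
[P,Q]=1,
\end{equation}
in which $Q$ and $P$ are monic ordinary differential operators of coprime orders $q,p\geq2$. It is a system of Painlev\'e type of order $2g=(p-1)(q-1)$, and describes the $(q,p)$ minimal model coupled to 2D gravity. The case $(2,3)$ is Painlev\'e I, and the case $(3,4)$ governs the Ising critical point of the $2$-matrix model \cite{DHL}. Its solutions are the isomonodromic deformations \cite{Moore} of a $q\times q$ polynomial system
\begin{equation}\label{ode}
\frac{\partial\Psi}{\partial\lambda}=N L(\lambda)\Psi .
\end{equation}
The parameter $N$ can be scaled away. The limit $N\to\infty$ is the regime of large initial conditions and large times.

A solution may be specified by its initial conditions or by its Stokes data. For the $(3,4)$ equation, Hayford \cite{Hay} constructed three Hamiltonians on the first of these spaces, found the generic dimension of the second, and left the analysis of both as an open problem. We determine the map between the two spaces at exponential order, for all $(q,p)$. The $g$ complex values of the Hamiltonians and the $2g$ real growth rates of the Stokes data turn out to determine each other, and every value of either occurs.

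\subsection{Connection to the Hubbard--Masur theorem.}
When $q=2$, the spectral curve $\det(y-L(\lambda))=0$ is a quadratic differential. The growth rates of the Stokes data are then transverse measures for the foliation $\re y\,d\lambda=0$. Hubbard and Masur \cite{HM} proved that quadratic differentials correspond homeomorphically to measured foliations. Wolf \cite{Wolf} gave a proof by harmonic maps to trees, and Gupta and Wolf \cite{GW} treated poles of higher order.

In higher rank there is no foliation. Fock and Goncharov \cite{FG} proposed the tropical points of a cluster variety as the replacement. That these should be parametrized by spectral curves is part of the conjectural picture of Gaiotto, Moore and Neitzke \cite{GMN} and of Kontsevich and Soibelman \cite{KS}. The usual approach is through spectral networks (see \cite{CN} for recent foundations), whose lines create new lines when they cross \cite{BNR}, and whose global behavior is hard to control.

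Closest to the present work is that of Katzarkov, Noll, Pandit and Simpson \cite{KNPS}. Building on Parreau \cite{Par12}, they showed that WKB growth rates are governed by a harmonic map to a building. That map depends a priori on an ultrafilter and on the family of connections. They conjectured that the growth is controlled by a building attached to the spectral curve alone, and that the sphere at infinity of the Hitchin base is the boundary complex of the character variety. Loftin, Tamburelli and Wolf \cite{LTW} computed growth rates along rays of cubic differentials. In the inverse direction, Eynard and Oukassi \cite{EO} proved in any rank that curves with purely imaginary periods exist, and Hayford \cite{Hay25} carried out a steepest descent analysis for one set of Stokes data of the $(3,4)$ equation. We know of no earlier proof of Theorem \ref{main} for any pair with $p,q\geq3$.

\subsection{Outline and Statement of Results.}
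Put $n=p+q$. Give $\lambda^kE_{ij}$ the degree $qk+i-j$, so that $\Lambda=\lambda E_{1q}+\sum_i E_{i+1,i}$ has degree one. A \textit{Lax matrix} is a traceless polynomial matrix
\[
L=\Lambda^p+(\text{terms of lower degree}),
\]
taken up to conjugation by the group $U$ of constant unipotent upper triangular matrices. With $\lambda=z^q$, its eigenvalues are the branches of a series $y=z^p+\cdots$, and
\begin{equation}\label{times}
\int y\,d\lambda=\frac qn z^n+\sum_{0<k<n,\ q\nmid k}t_kz^k+O(z^{-1}).
\end{equation}
This fixes the constant of integration and defines the \textit{times} $t=(t_k)$, where $t_1=x$. In \S2 we complete $t$ to coordinates $(t,u)$ on the space of Lax matrices, and we call $u\in\CC^{2g}$ the \textit{initial condition}. The spectral curve is
\[
\det(y-L)=y^q-\lambda^p+\sum_{qi+pj<pq}c_{ij}\lambda^iy^j=0 .
\]
The $g$ coefficients with $qi+pj<pq-n$ form a vector $H(t,u)\in\CC^g$, and the others are polynomials in $t$. We write $\Sigma_{t,b}$ for the curve with $H=b$. For $(q,p)=(3,4)$, the vector $H$ consists of the Hamiltonians $H_1,H_2,H_5$ of \cite{Hay}, up to a triangular change of variables.

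The \textit{Stokes manifold} $\cM$ is the space of $q\times n$ matrices whose $n$ cyclically consecutive maximal minors equal $1$, modulo $SL_q(\CC)$. The $n$ subdominant solutions of \eqref{ode} define a point $\cR_N(t,u)\in\cM$. Let $X_1,\dots,X_{2g}$ be the minors with column sets
\[
\{1,\dots,i\}\cup\{i+j+1,\dots,q+j\},\qquad 0<i<q,\quad 0<j<p .
\]
They form a cluster, and every regular function on $\cM$ is a Laurent polynomial $f=\sum f_\nu X^\nu$. For $a\in\RR^{2g}$, put $f^{\trop}(a)=\max\{\nu\cdot a: f_\nu\neq0\}$.

\begin{defn}
A sequence $m_N\in\cM$ has \textit{tropical limit} $a$ if $N^{-1}\log|f(m_N)|\to f^{\trop}(a)$ for every nonzero $f\in\QQ[X_1,\dots,X_{2g}]$.
\end{defn}

For example, $X=\exp(Na+i\phi)$ has tropical limit $a$ if the numbers $e^{i\phi_j}$ are algebraically independent. We call such phases $\phi$ \textit{generic}.

\begin{theorem}\label{main}
For every $t$ there is a homeomorphism
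\[
h_t:\RR^{2g}\longrightarrow\CC^g,
\]
with $h_t(a)$ continuous in $(t,a)$, which has the following properties.
\begin{enumerate}
\item \textit{(Direct problem.)} For every nonzero regular function $f$ on $\cM$,
\[
\lim_{N\to\infty}\frac1N\log\big|f(\cR_N(t,u))\big|=f^{\trop}\big(h_t^{-1}(H(t,u))\big)
\]
in $L^1_{loc}$ with respect to $u$.
\item \textit{(Inverse problem.)} Let $m_N$ have tropical limit $a$. There is a bounded sequence $(t_N,u_N)$ with $\cR_N(t_N,u_N)=m_N$, where $t_N$ differs from $t$ only in the coordinate $x$, and by at most $1/N$. For every bounded sequence with these Stokes data and with $t_N\to t$,
\[
H(t_N,u_N)\to h_t(a).
\]
\item \textit{(Periods.)} Each point of a dense open subset of $\CC^g$ has a neighborhood on which
\[
h_t^{-1}(b)=\Big(\re\oint_{\gamma_i}y\,d\lambda\Big)_{i=1}^{2g}
\]
for a basis $\gamma_i$ of $H_1(\Sigma_{t,b},\QQ)$. For fixed $a$, the real parts of the periods of $\Sigma_{t,h_t(a)}$ are locally constant in $t$ wherever this curve is smooth.
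\end{enumerate}
\end{theorem}

By part 1, a change of cluster changes $h_t$ by the tropicalized transition map. The domain of $h_t$ is therefore intrinsically the Fock--Goncharov space of tropical points of $\cM$, that is, the positive tropical Grassmannian of \cite{SpW}. For the Ising model, the space of values of $(H_1,H_2,H_5)$ is thus identified with the tropical cluster variety of type $E_6$.

Conservation of the real parts of the periods is the integrated form of the Whitham equations, cf.\ \cite{Kri}. By part 3, the homeomorphisms $h_{t'}\circ h_t^{-1}$ extend the Whitham flow to all times and all curves. By parts 1 and 2, this extension is the one followed by actual solutions with generic large initial conditions.

The proof uses no spectral networks. In \S2 we show that $\cR_N$ preserves volume up to a constant factor. In \S3 we construct $h_t$, and in \S4 we show that it is H\"older continuous. In \S5 we observe that the growth rates in part 1 are plurisubharmonic in $u$, and so are constant on the fibers of $H$. This inverts $h_t$ almost everywhere. The H\"older estimate and the preservation of volume then remove the exceptional set.

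\subsection{Notations.}
\begin{itemize}
\item $N\geq1$ is real, and tends to infinity along an arbitrary sequence. The constants $C,c>0$ do not depend on $N$.
\item $t+\xi/N$ denotes $t$ with $x$ replaced by $x+\xi/N$.
\item For $m\in\cM$, $|m|$ is the largest modulus of a maximal minor. The vectors $v_k(m)$, $k\bmod n$, are the columns of the representative of $m$ which begins with the identity matrix. Their entries are minors, up to sign.
\item $\varphi(z)$ is the real part of \eqref{times}, and $|E|$ is the Lebesgue measure of a set $E$.
\end{itemize}

\section{Initial Conditions and Stokes Data.}
We first collect the classical facts that we need about the two spaces, and then compare their volume forms.

\subsection{The space of initial conditions.}
For $\rho>0$, let $\rho\cdot L$ be obtained by multiplying the degree $d$ part of $L$ by $\rho^{p-d}$. A function has \textit{weight} $w$ if this multiplies it by $\rho^w$. Thus $t_k$ has weight $n-k$.

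\begin{prop}\label{coords}
The Lax matrices form an affine space with homogeneous coordinates $(t,u)$, where $u_1,\dots,u_{2g}$ have positive weights with sum $gn$. If $\Sigma_{t,b}$ is smooth, the fiber $\{u:H(t,u)=b\}$ is nonempty and irreducible.
\end{prop}

\begin{proof}
A weighted homogeneous polynomial map between spaces with positive weights is triangular, so it is an isomorphism as soon as its linear part is. Drop the trace condition for the moment, so that all of $t_1,\dots,t_{n-1}$ occur. Give $E_{i,i+w}\in\operatorname{Lie}U$ the weight $w$.

The polynomial matrices commuting with $\Lambda^p$ form $\CC[\Lambda]$, so $\operatorname{ad}\Lambda^p$ is injective on $\operatorname{Lie}U$. Let $\mathfrak s$ be a graded complement to its image in the matrices of degree less than $p$. Conjugation then identifies $U\times(\Lambda^p+\mathfrak s)$ with the space of all $L$. The space $\mathfrak s$ has $\min(w,n-w,p,q)$ coordinates of weight $w$ for $0<w<n$, and $pq$ in all.

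By first-order perturbation theory, the linear part of $t_k$ is a nonzero multiple of the sum of the coefficients of degree $k-q$ in $L$. So $t_k$ may be taken as one of the coordinates of weight $n-k$. There remain $pq-n+1=2g$ coordinates, whose weights are symmetric under $w\mapsto n-w$. The trace vanishes exactly when $t_k=0$ for all multiples $k$ of $q$.

Finally, the Burchnall--Chaundy correspondence identifies the fiber over a smooth curve with the complement of the theta divisor in its Jacobian \cite[\S6]{SW}.
\end{proof}

The \textit{size} of $(t,u)$ is the maximum of $|c|^{1/w}$ over its coordinates $c$, where $w$ is the weight of $c$.

Let $\mathcal Q$ be the polynomial part of the series $Z=\Lambda+\cdots$ which commutes with $L$ and satisfies $Z^q=\lambda$. In the variable $\xi=Nx$, the string equation reads
\[
\frac{dL}{d\xi}=[\mathcal Q,L]+\frac1N\frac{\partial\mathcal Q}{\partial\lambda},
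\]
cf.\ \cite[Appendix A]{Hay}. This defines a polynomial vector field $\cV_0+N^{-1}\cV_1$ in the coordinates $(t,u)$. It moves $x$ with speed $1/N$ and fixes the other times. The field $\cV_0$ preserves $t$ and $H$. Rescaling by $\rho^{-1}$ replaces $N$ by $N\rho^n$ and $\xi$ by $\rho\xi$.

\begin{lemma}\label{decay}
If $t=0$ and $H(t,u)=0$, the trajectory of $\cV_0$ through $(t,u)$ is rational in $\xi$ and tends to the origin as $\xi\to\infty$.
\end{lemma}

\begin{proof}
The matrix $L$ has the eigenvalue $z^p$, with an eigenvector $(w_{q-1},\dots,w_0)^T$ whose entries $w_i=z^i+\cdots$ are rational in $z$. Their $\CC[z^q]$-span $W$ is a module over $\CC[z^p,z^q]$, a ring containing all large powers of $z$. The $\CC[z]$-module generated by $W$ is principal. After multiplying the eigenvector by a rational function $1+O(z^{-1})$, we therefore have $z^M\CC[z]\subset W\subset z^{-M}\CC[z]$ for some $M$.

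The $\tau$-function of such a space is a polynomial \cite[\S\S7--8]{SW}. Its part of top weight is a single Schur function, and so contains a pure power of $\xi$. Hence the Baker function is $\psi=e^{\xi z}(1+\sum_{i\leq M}c_i(\xi)z^{-i})$, with rational $c_i$ vanishing at infinity. Modulo $U$, the trajectory is the matrix of multiplication by $z^p$ in the $\CC[\lambda]$-basis $\partial_\xi^{q-1}\psi,\dots,\psi$. This matrix tends to $\Lambda^p$.
\end{proof}

\subsection{The Stokes manifold.}
Since $q$ and $n$ are coprime, $\cM$ is the quotient of the open positroid variety in $Gr(q,n)$ by a free torus action. Its relation to Stokes data is discussed in \cite{STWZ}. We use the following facts \cite{Scott,Lam}:
\begin{itemize}
\item $\cM$ is smooth, irreducible and affine, and $X$ identifies $\{X_1\cdots X_{2g}\neq0\}$ with $(\CC^*)^{2g}$.
\item Every maximal minor is a Laurent polynomial in $X$ with integer coefficients.
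\item The form $\Omega=d\log X_1\wedge\dots\wedge d\log X_{2g}$ is regular on all of $\cM$.
\end{itemize}
Volumes in $\cM$ are taken with respect to $|\Omega|^2$. In the coordinates $X=\exp(Na+i\phi)$, this measure is a constant times $N^{2g}\,da\,d\phi$.

\begin{lemma}\label{volume}
For every $C$, the set $\{|m|\leq e^{CN}\}$ has volume $O(N^{2g})$. If $A$ is large enough, the part of this set where some $|X_i|\leq e^{-AN}$ has volume tending to zero.
\end{lemma}

\begin{proof}
Embed $\cM$ by its minors, and resolve its projective closure so that the hyperplane at infinity and $\{X_1\cdots X_{2g}=0\}$ pull back to a normal crossing divisor. Cover by finitely many polydiscs. In each, let $x_j$ be the coordinates cutting out the components at infinity, and $x_j'$ the others.

Each $X_i$ is a unit times a monomial. Hence $\Omega$ has at most simple poles, and these lie on the divisors $x_j=0$. Also $|m|$ is comparable to a product of negative powers of all the $x_j$. Thus $|m|\leq e^{CN}$ forces $|x_j|\geq e^{-C'N}$, and integration gives the first claim. If moreover $|X_i|\leq e^{-AN}$ with $A$ large, then some $|x'_j|\leq e^{-N}$. This gives a further factor $e^{-2N}$.
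\end{proof}

\subsection{The Riemann--Hilbert map.}
The $n$ rays $z^n<0$ project to the rays $\arg\lambda=(q+2k)\pi/n$. Let $S_k$ be the sector of half-opening $(q+\frac12)\pi/n$ about the $k$-th ray, and $z_k(\lambda)$ the corresponding branch of $\lambda^{1/q}$ on it. The sets $S_k\cap\dots\cap S_{k+q-1}$ cover $\CC^*$, and on each of them $z_k,\dots,z_{k+q-1}$ are the $q$ distinct branches. On $S_k\cap S_{k+q}$ we have $z_k=z_{k+q}$, and this branch has the largest value of $\re z^n$.

Put $D(z)=\diag(z^{(q-1)/2},\dots,z^{(1-q)/2})$. The following two statements are classical \cite{Wasow,Fed}. They hold uniformly for $N\geq1$, and locally uniformly in $L$.
\begin{itemize}
\item[(W1)] Near a point where the eigenvalues $y_j$ of $L$ are distinct, \eqref{ode} has a fundamental solution $G(\lambda)\exp\big(N\int\diag(y_j)\,d\lambda\big)$ with $G$ and $G^{-1}$ bounded.
\item[(W2)] For a large enough $R$, there is a unique solution $\psi_k$, holomorphic in $L$, such that
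\[
\psi_k=D(z_k)\big((1,\dots,1)^T+O(z_k^{-1})\big)\exp\Big(N\int^{z_k}y\,d\lambda\Big),\qquad \lambda\in S_k,\ |\lambda|\geq R .
\]
\end{itemize}
The determinants of $q$ consecutive $\psi_k$ are nonzero universal constants. As $q$ and $n$ are coprime, we may rescale the $\psi_k$ by universal constants to make these minors $1$. This defines $m=\cR_N(t,u)$. The fundamental matrix $\Psi=(\psi_1,\dots,\psi_q)$ has determinant $1$, and $\psi_k=\Psi v_k(m)$. Scaling, (W2) and Gronwall's inequality give
\begin{equation}\label{gronwall}
\cR_N(t,u)=\cR_1\big(N^{1/n}\cdot(t,u)\big),\qquad |\cR_N(t,u)|\leq e^{CN},\qquad \|\Psi(\lambda)^{\pm1}\|\leq e^{CN},
\end{equation}
the bounds being uniform on compact sets of $(t,u,\lambda)$.

We also use three standard properties of $\cR_N$ \cite{JMU,Mal,FIKN}. First, it is constant along $\cV_0+N^{-1}\cV_1$. Second, it is injective for fixed $t$: by Liouville's theorem, the ratio of two fundamental matrices with equal Stokes data lies in $U$. Third, its image for fixed $t$ is dense. Indeed, the Riemann--Hilbert problem fails to be solvable only on an analytic subset of $\cM$, which is proper because the image is nonempty.

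\begin{prop}\label{jacobian}
For fixed $t$, we have $\cR_N^*\Omega=JN^g\,du_1\wedge\dots\wedge du_{2g}$, where $J\neq0$ depends only on $q$, $p$ and the choice of coordinates.
\end{prop}

\begin{proof}
By scaling, it suffices to take $N=1$. The coefficient $J(t,u)$ is entire, and is not identically zero, by injectivity. Let $\rho\geq1$, and let $t$ have size at most $\rho$. By \eqref{gronwall}, the polydisc of those $u$ of size at most $\rho$ is mapped injectively into $\{|m|\leq\exp(C\rho^n)\}$. By Lemma \ref{volume}, the integral of $|J|^2$ over this polydisc is $O(\rho^{2gn})$. By Proposition \ref{coords}, the polydisc has measure $c\rho^{2gn}$. Thus $|J|^2$ has bounded means over polydiscs which exhaust the $(t,u)$-space, and $J$ is constant.
\end{proof}

Write $X(\cR_N(t,u))=\exp\big(Na_N(t,u)+i\phi_N(t,u)\big)$, wherever no $X_i$ vanishes.

\begin{cor}\label{generic}
The injective map $u\mapsto(a_N,\phi_N)$ multiplies Lebesgue measure by a constant independent of $N$ and $t$. On any bounded set of $u$, and uniformly for bounded $t$:
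\begin{enumerate}
\item there is an $A$ such that the measure of $\{|a_N|>A\}$ tends to zero;
\item for each nonzero Laurent polynomial $f$, we have $N^{-1}\log|f\circ\cR_N|-f^{\trop}(a_N)\to0$ in measure.
\end{enumerate}
\end{cor}

\begin{proof}
The first sentence restates Proposition \ref{jacobian}, and part 1 follows from \eqref{gronwall} and Lemma \ref{volume}. For part 2, the trigonometric polynomials $\phi\mapsto e^{-Nf^{\trop}(a)}f(e^{Na+i\phi})$ lie in a compact family which does not contain zero. The set where such a polynomial has modulus less than $\epsilon$ therefore has measure tending to zero with $\epsilon$, uniformly in $N$ and $a$.
\end{proof}

\section{The Inverse Problem.}
In this section we construct $h_t$. The passage from \eqref{ode} to a family of non-archimedean norms is taken from \cite{Par12,KNPS}. The use of a subharmonic distance to prove uniqueness is standard for harmonic maps.

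\subsection{Norms.}
Let $K$ be a field with a non-archimedean absolute value, and put $\ell(c)=\log|c|$. By a \textit{norm} on $K^q$ we mean a function
\[
\alpha\Big(\sum_jc_je_j\Big)=\max_j\big(\ell(c_j)+r_j\big),
\]
where $e_j$ is a basis and $r_j\in\RR$. We say that the basis \textit{splits} $\alpha$ with \textit{weights} $r_j$, and put $\vol\alpha=\sum r_j-\ell(\det(e_1,\dots,e_q))$. Suppose that $\alpha'$ is split by $e_j'=\sum_iC_{ij}e_i$ with weights $r_j'$. Then
\begin{equation}\label{sup}
\sup_{v\neq0}\big(\alpha(v)-\alpha'(v)\big)=\max_{i,j}\big(\ell(C_{ij})+r_i-r_j'\big).
\end{equation}
Cramer's rule now shows that $\vol$ is well defined, and that
\begin{equation}\label{cramer}
\alpha\leq\alpha'\quad\Longrightarrow\quad\alpha'\leq\alpha+\vol\alpha'-\vol\alpha .
\end{equation}

Any two norms are split by a common basis. The Euclidean distance between their weights is a CAT(0) metric $d$ \cite{Par00}. We need two consequences of this \cite{Sturm}. If $\alpha_r$ has weights $r$ in a fixed basis, then $d^2(\alpha_r,\beta)-|r|^2$ is convex in $r$, for every norm $\beta$. Also, Reshetnyak's inequality holds:
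\begin{equation}\label{resh}
d^2(\alpha',\beta)+d^2(\alpha,\beta')-d^2(\alpha,\beta)-d^2(\alpha',\beta')\leq2\,d(\alpha,\alpha')\,d(\beta,\beta').
\end{equation}

A norm extends to any valued extension of $K$, with the same splitting bases and weights. Any two valued extensions of a field embed isometrically, over that field, in a common one. To see this, take a point in the spectrum of their completed tensor product \cite{Berk}.

\subsection{Harmonic families.}
\begin{defn}
Let $m\in\cM(K)$. A \textit{harmonic family} with Stokes data $m$ and curve $\Sigma_{t,b}$ is a locally Lipschitz family $\alpha_\lambda$, $\lambda\in\CC$, of norms of volume zero, such that:
\begin{itemize}
\item[(H1)] Near each point where the roots $y_j$ of $\Sigma_{t,b}$ are distinct, one basis splits all the $\alpha_\lambda$, with weights $\varphi_j$ satisfying $d\varphi_j=\re y_j\,d\lambda$.
\item[(H2)] For $|\lambda|\geq R$ in $S_k\cap\dots\cap S_{k+q-1}$, the basis $v_k(m),\dots,v_{k+q-1}(m)$ splits $\alpha_\lambda$, with weights $\varphi(z_k),\dots,\varphi(z_{k+q-1})$.
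\end{itemize}
\end{defn}
Condition (H1) omits only finitely many points.

Fix a free ultrafilter on the sequence of values of $N$. Let $K$ consist of the sequences $c_N$ for which the ultralimit $\ell(c)=\lim N^{-1}\log|c_N|$ is less than $+\infty$, modulo those for which it is $-\infty$. This is a non-archimedean valued field.

\begin{lemma}\label{limit}
Let $(t_N,u_N)\to(t,u)$, with fundamental matrices $\Psi_N$ and Stokes data $m_N$. Then the ultralimit
\[
\alpha_\lambda(v)=\lim N^{-1}\log|\Psi_N(\lambda)v_N|
\]
is a harmonic family with Stokes data $(m_N)\in\cM(K)$ and curve $\Sigma_{t,H(t,u)}$.
\end{lemma}

\begin{proof}
By \eqref{gronwall}, the sequence $\Psi_N(\lambda)$ defines an element of $SL_q(K)$. The columns of its inverse split $\alpha_\lambda$ with zero weights. Gronwall's inequality gives the Lipschitz bound, and (W1) gives (H1). By (W2), $\alpha_\lambda(v_k)=\varphi(z_k)$. These numbers sum to zero over the $q$ branches, so \eqref{cramer} gives (H2).
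\end{proof}

\begin{lemma}\label{unique}
Two harmonic families over the same field, with the same Stokes data and the same times, are equal and have the same curve.
\end{lemma}

\begin{proof}
The function $\sup_v(\alpha_\lambda(v)-\alpha'_\lambda(v))$ is continuous. By \eqref{sup} and (H1), it is locally a maximum of harmonic functions away from a finite set. It is therefore subharmonic on $\CC$. It tends to zero at infinity by (H2) and \eqref{times}. So $\alpha\leq\alpha'$, and by symmetry $\alpha=\alpha'$. By (H2), the curves agree.
\end{proof}

\begin{cor}\label{curves}
In the situation of Lemma \ref{limit}:
\begin{enumerate}
\item If $m_N$ has tropical limit $a$, then $H(t,u)$ depends only on $t$ and $a$.
\item If $t=0$ and $|m_N|=e^{o(N)}$, then $H(t,u)=0$.
\end{enumerate}
\end{cor}

\begin{proof}
Let $K_a$ be the field $\QQ(X_1,\dots,X_{2g})$ with $\ell(f)=f^{\trop}(a)$. In part 1, evaluation at $m_N$ embeds $K_a$ isometrically in $K$, and the vectors $v_k$ are defined over $K_a$. Given two such sequences, embed their fields in a common extension of $K_a$, and apply Lemma \ref{unique}.

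In part 2, all minors have $\ell\leq0$. On $S_k\cap\dots\cap S_{k+q-1}$, consider the norm split by $v_k,\dots,v_{k+q-1}$ with weights $\frac qn\re z_j^n$. The vector $v_{k+q}$ is a combination of this basis with minors as coefficients, and $v_k$ has the largest weight on $S_k\cap S_{k+q}$. By \eqref{cramer}, consecutive definitions agree. We obtain a harmonic family with curve $y^q=\lambda^p$, and Lemma \ref{unique} applies.
\end{proof}

\subsection{Construction of $h_t$.}
Solutions of the string equation have poles, so $u$ cannot be bounded in terms of the Stokes data at a fixed time. A small shift in $x$ repairs this.

\begin{prop}\label{bounded}
For every $C$ there is a $C'$ such that the following hold for all $t$ of size at most $C$.
\begin{enumerate}
\item If $N\geq1$ and $|m|\leq e^{CN}$, then $m=\cR_N(t+\xi/N,u)$ for some $|\xi|\leq1$ and some $u$ of size at most $C'$.
\item If $|H(t,u)|\leq C$, the trajectory of $\cV_0$ through $(t,u)$ reaches a point of size at most $C'$.
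\end{enumerate}
\end{prop}

\begin{proof}
Let $\mathcal N$ be the compact set of points of size $1$ with $t=0$ and $H=0$. By Lemma \ref{decay} and compactness, there are a neighborhood $\mathcal O$ of $\mathcal N$ and constants $A,\epsilon_0$ with the following property. From any point of $\mathcal O$, and for $0\leq\epsilon\leq\epsilon_0$, the flow of $\cV_0+\epsilon\cV_1$ reaches size $\frac12$ along a path of length at most $A$ in the $\xi$-plane.

For part 1, suppose first that $m=\cR_N(t,u)$, where $(t,u)$ has size $\rho$. The point $\rho^{-1}\cdot(t,u)$ has size $1$, and has Stokes data $m$ for the parameter $N'=N\rho^n$. Along any sequence with $\rho\to\infty$, its times tend to zero and $\log|m|=o(N')$. By Corollary \ref{curves}, all its limit points lie in $\mathcal N$. Hence it lies in $\mathcal O$ once $\rho$ exceeds a constant $C'$, which depends only on the bounds for $t$ and $N^{-1}\log|m|$.

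Undoing the scaling, we can halve the size along a path of length at most $A/\rho$, without changing $m$. Repeat until the size is at most $C'$. The total length is at most $2A/C'$, which we may take to be less than $1$. In particular the times remain bounded throughout. This proves part 1 on the dense image of $\cR_N(t,\cdot)$, and the general case follows by compactness of the set of allowed $(\xi,u)$.

Part 2 is proved in the same way with $\epsilon=0$. Here the rescaled point approaches $\mathcal N$ by the homogeneity of $H$.
\end{proof}

Given $(t,a)$, take any sequence with tropical limit $a$. Proposition \ref{bounded} supplies bounded $(t_N,u_N)$ with these Stokes data. By Corollary \ref{curves}, $H(t_N,u_N)$ has a limit which depends only on $(t,a)$. We define $h_t(a)$ to be this limit. Part 2 of Theorem \ref{main} then holds.

\begin{lemma}\label{proper}
The point $h_t(a)$ is continuous in $(t,a)$, and each $h_t$ is proper.
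\end{lemma}

\begin{proof}
Let $(t^i,a^i)\to(t,a)$. For each $i$, choose a sufficiently late term of a sequence defining $h_{t^i}(a^i)$. Tropical limits involve only countably many polynomials, so we may arrange that the chosen terms form a bounded sequence whose Stokes data have tropical limit $a$. Hence $h_{t^i}(a^i)\to h_t(a)$.

Suppose that $|h_t(a)|\leq C$, and take a convergent sequence $(t_N,u_N)$ defining $h_t(a)$. Apply part 2 of Proposition \ref{bounded} to its limit, and follow $\cV_0+N^{-1}\cV_1$ along the same path. For large $N$ we reach size at most $C'+1$. By \eqref{gronwall}, $\Delta^{\trop}(a)\leq C''$ for every minor $\Delta$, where $C''>0$ does not depend on $a$. These inequalities define a convex neighborhood of the origin. It has finite measure by Lemma \ref{volume}, and so is bounded.
\end{proof}

\subsection{Periods.}
\begin{prop}\label{periods}
If $\Sigma_{t,h_t(a)}$ is smooth, the real parts of the periods of $y\,d\lambda$ lie in $\QQ a_1+\dots+\QQ a_{2g}$.
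\end{prop}

\begin{proof}
Let $\alpha$ be a corresponding harmonic family over $K\supset K_a$. Take two bases as in (H1) on overlapping discs, indexed by the sheets and related by $e'_j=\sum_i C_{ij}e_i$. Then $\varphi'_j=\max_i(\ell(C_{ij})+\varphi_i)$. By the maximum principle, each term on the right either equals $\varphi_j'$ identically or is everywhere smaller. The differentials $d\varphi_i$ are distinct, so equality holds exactly for $i=j$.

It follows that the entries $C_{jj}$ multiply under successive changes of basis, modulo the group $K_1=\{c:\ell(c-1)<0\}$. Let $\gamma$ be a loop on the curve which avoids the fibers with multiple roots. The product $c$ of these entries along $\gamma$ has a class in $K^*/K_1$ that depends only on $\alpha$ and $\gamma$, and $\ell(c)=\pm\re\oint_\gamma y\,d\lambda$.

Suppose that $\ell(c)$ is not in the rational span of the $a_i$. Then the nonzero terms of any polynomial in $c$ over $K_a$ have distinct absolute values. So $c\mapsto-c$ is an isometric automorphism of $K_a(c)$. There are therefore two embeddings of $K$ in a larger valued field which agree on $K_a$ and have opposite values at $c$. By Lemma \ref{unique}, they give the same extension of $\alpha$. Hence $\ell(-1-1)<0$, whereas $\ell(2)=0$.
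\end{proof}

\section{H\"older Continuity of $h_t$.}
The harmonic families for two values of $a$ have different Stokes data, so the maximum principle cannot compare them. We transport one to the Stokes data of the other by complex interpolation, and compare energies. The idea behind this is that energy is plurisubharmonic on a character variety \cite{Hitchin}.

We use the theorem of Wiener and Masani \cite{WM} in the following form. Let $\Psi$ be a measurable matrix function on the boundary of a disc or strip, with $\Psi^{\pm1}$ bounded. Then there is a holomorphic $G$ inside, with $G^{\pm1}$ bounded, such that $G^*G=\Psi^*\Psi$ almost everywhere on the boundary.

\begin{prop}\label{holder}
For $a,a'$ in a compact set, $|h_t(a)-h_t(a')|\leq C|a-a'|^{1/2}$.
\end{prop}

\begin{proof}
It suffices to treat $a'=a+se$, where $\pm e$ is a coordinate vector and $0<s<\frac12$. Let $y_j,\varphi$ refer to the curve $h_t(a)$, and $y_j',\varphi'$ to the curve $h_t(a')$.

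\textit{Step 1: interpolation.} Fix generic phases $\phi$. For $w$ in the strip $0\leq\re w\leq1$, let $m_N(w)$ have coordinates $\exp(N(a+we)+i\phi)$. Proposition \ref{bounded} gives uniformly bounded Lax matrices with these Stokes data and with times $t+O(1/N)$. The set of allowed choices is compact and has closed graph in $w$, so we may choose measurably. Let $\Psi_N(\lambda;w)$ be the fundamental matrices, and take one radius $R$ in (W2) for all of them.

For each nonzero $f\in\QQ[X]$, we have $N^{-1}\log|f(m_N(w))|\to f^{\trop}(a)$ locally in measure on the left edge $\re w=0$, as in Corollary \ref{generic}. Pass to a subsequence along which $m_N(w)$ has tropical limit $a$ for almost every such $w$, and along which the Lax matrices at $w=s$ converge. The latter define a harmonic family $\alpha$ with curve $h_t(a')$.

For each $\lambda$, let $G_N(\lambda;w)$ be the Wiener--Masani factor of the boundary values of $\Psi_N(\lambda;\cdot)$. Then $|\det G_N|=1$ and $\|G_N^{\pm1}\|\leq e^{CN}$. Define norms of volume zero, over the same field as $\alpha$, by
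\[
\beta_\lambda(v)=\lim N^{-1}\log|G_N(\lambda;s)v_N| .
\]

\textit{Step 2: bounds for $\beta$.} For a matrix $F$ with $|\det F|=1$, let $\delta(F)$ be the Euclidean norm of the vector of logarithms of its singular values. By the singular value decomposition, $d(\beta_\lambda,\beta_\mu)$ is the ultralimit of $N^{-1}\delta(G_N(\mu;s)G_N(\lambda;s)^{-1})$.

The function $\delta$ is a supremum of nonnegative combinations of the functions $\log\|\wedge^kF\|$. Thus $\delta^2(G_N(\mu;w)G_N(\lambda;w)^{-1})$ is bounded and subharmonic in $w$. Its boundary values are those computed from $\Psi_N$. The right edge has harmonic measure $s$ at $w=s$, and there we use Gronwall's inequality. At almost every point of the left edge, every limit family has the curve $h_t(a)$, and (H1) bounds its distances by lengths of segments. By Fatou's lemma, for $|\lambda|,|\mu|\leq4R$,
\begin{equation}\label{speed}
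d^2(\beta_\lambda,\beta_\mu)\leq\bigg(\int_{[\lambda,\mu]}\Big(\sum_j(\re y_j\,d\lambda)^2\Big)^{1/2}\bigg)^2+Cs|\lambda-\mu|^2 .
\end{equation}

Apply the same reasoning to $\log|G_N(\lambda;w)v_k(m_N(w))|$, using (W2). This gives $\beta_\lambda(v_k)\leq\varphi(z_k)+Cs$ for $\lambda\in S_k$ with $R\leq|\lambda|\leq4R$. Let $\tilde\beta_\lambda$ be split by a basis from (H2), with the weights $\varphi(z_k)$. The same basis splits $\alpha_\lambda$, with the weights $\varphi'(z_k)$. By \eqref{cramer},
\begin{equation}\label{flat}
d(\beta_\lambda,\tilde\beta_\lambda)\leq Cs,\qquad R\leq|\lambda|\leq4R .
\end{equation}

\textit{Step 3: comparison of energies.} Put
\[
B(\lambda,\mu)=d^2(\alpha_\mu,\beta_\lambda)-d^2(\alpha_\lambda,\beta_\lambda)-d^2(\alpha_\lambda,\alpha_\mu).
\]
Inequality \eqref{resh} implies that
\begin{equation}\label{quad}
d^2(\beta_\lambda,\beta_\mu)-d^2(\alpha_\lambda,\alpha_\mu)\geq B(\lambda,\mu)+B(\mu,\lambda).
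\end{equation}
Let $0\leq\eta\leq1$ be smooth, equal to $1$ for $|\lambda|\leq2R$ and to $0$ for $|\lambda|\geq3R$. Set $\mu=\lambda+\epsilon\zeta$ with $|\zeta|=1$. Multiply \eqref{quad} by $\epsilon^{-2}(\eta(\lambda)+\eta(\mu))$, average over $\zeta$, and integrate over $\lambda$. By \eqref{speed} and (H1), the upper limit of the left side as $\epsilon\to0$ is at most
\[
\int\eta\sum_j\big(|y_j|^2-|y'_j|^2\big)+Cs .
\]
By the symmetry between $\lambda$ and $\mu$, the right side equals
\begin{equation}\label{twoterms}
\frac4{\epsilon^2}\iint\eta(\lambda)B(\lambda,\mu)+\frac2{\epsilon^2}\iint\big(\eta(\mu)-\eta(\lambda)\big)B(\lambda,\mu).
\end{equation}

For a fixed norm $\beta$, convexity and (H1) show that $d^2(\alpha_\mu,\beta)$ has Laplacian in $\mu$ at least $2\sum|y_j'|^2$. By continuity, this also holds across the finitely many exceptional points. The $\zeta$-average of the first two terms of $B$ is thus at least $\frac12\epsilon^2\sum|y'_j|^2-o(\epsilon^2)$. The average of $d^2(\alpha_\lambda,\alpha_\mu)$ is at most $\frac12\epsilon^2\sum|y'_j|^2+o(\epsilon^2)$. Both estimates are uniform, so the first term of \eqref{twoterms} has nonnegative lower limit.

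In the second term, \eqref{resh} and \eqref{flat} let us replace $\beta$ by $\tilde\beta$, which changes $B$ by $O(\epsilon s)$. All the norms involved then share a splitting basis. Writing $\kappa_j=\varphi_j-\varphi'_j$ for the differences of the weights, we get
\[
B(\lambda,\mu)=-2\epsilon\sum_j\kappa_j\,\zeta\cdot\nabla\varphi'_j+O(\epsilon s+\epsilon^2).
\]
Letting $\epsilon\to0$, we conclude that
\[
\int\eta\sum_j\big(|y_j|^2-|y'_j|^2\big)+Cs\geq-2\int\sum_j\kappa_j\,\nabla\eta\cdot\nabla\varphi_j' .
\]

\textit{Step 4: conclusion.} Exchange $a$ and $a'$, keeping the same $R$ and $\eta$, and add the two inequalities. The energies cancel. The function $\varphi-\varphi'$ is harmonic in $z$ and is $O(z^{-1})$, so integration by parts gives
\[
Cs\geq\int\sum_j\kappa_j\,\nabla\eta\cdot\nabla\kappa_j=\int(1-\eta)\sum_j|y_j-y_j'|^2 .
\]
Hence $|y_j-y'_j|\leq C\sqrt s$ on $|\lambda|=4R$. The coefficients of the two characteristic polynomials therefore differ by at most $C\sqrt s$.
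\end{proof}

\section{The Direct Problem.}
Fix $t$, and abbreviate $H(t,u)$ to $H(u)$.

\subsection{A plurisubharmonic inverse.}
\begin{lemma}\label{sub}
Every sequence $N\to\infty$ has a subsequence along which $a_N(t+\xi/N,u)$ converges, almost everywhere and in $L^1_{loc}$ with respect to $(\xi,u)$. The limit $a_\infty$ has plurisubharmonic components, and $h_t(a_\infty)=H(u)$ almost everywhere. The same holds for the functions $a_N(t,u)$ of $u$ alone.
\end{lemma}

\begin{proof}
The components of $a_N$ are plurisubharmonic, and are locally uniformly bounded above by \eqref{gronwall}. By part 1 of Corollary \ref{generic}, no subsequence tends to $-\infty$. So a convergent subsequence exists. By part 2 of the same corollary, along a further subsequence the Stokes data have tropical limit $a_\infty$ at almost every point. The definition of $h_t$ gives the identity.
\end{proof}

\begin{prop}\label{inverse}
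There is a map $\sigma:\CC^g\to[-\infty,\infty)^{2g}$ with plurisubharmonic components, such that:
\begin{enumerate}
\item $h_t(\sigma(H(u)))=H(u)$ for almost every $u$.
\item For each compact set in $\RR^{2g}$, there are a compact $\mathcal K\subset\CC^{2g}$ and a $c>0$ such that
\[
\big|\{u\in\mathcal K:\sigma(H(u))\in E\}\big|\geq c\,|E|
\]
for every closed ball $E$ in that set.
\end{enumerate}
\end{prop}

\begin{proof}
Take $a_\infty(\xi,u)$ from Lemma \ref{sub}. The bound \eqref{gronwall} is uniform for $|\xi|\leq N$. So the components of $a_\infty$ are bounded above in $\xi$, and hence do not depend on $\xi$.

The function $a_N(t+\xi/N,u)$ is constant along the string equation. In the variables $(\xi,u)$, this vector field tends to $\partial_\xi+\cV_0$. Thus $a_\infty$ is invariant under the local flow of $\cV_0$ almost everywhere, and, being plurisubharmonic, everywhere. By part 2 of Proposition \ref{bounded}, its components are bounded above on the preimage under $H$ of any compact set.

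A plurisubharmonic function which is bounded above on a smooth irreducible affine variety is constant. By Proposition \ref{coords}, we therefore have $a_\infty=\sigma\circ H$ over a dense Zariski open subset of $\CC^g$. We may assume that $H$ is a submersion over this subset, so that $\sigma$ is plurisubharmonic there. It is locally bounded above on $\CC^g$, and so extends plurisubharmonically. This proves part 1.

For part 2, let $m$ have coordinates $\exp(Na+i\phi)$ with $a\in E$. Apply Proposition \ref{bounded}, and then follow the string equation for a further short time. We find a fixed compact $\mathcal K$, and a disc of fixed radius in $\{|\xi|\leq2\}$, for all points of which $m\in\cR_N(t+\xi/N,\mathcal K)$. Integrate over $(a,\phi)$, and use Corollary \ref{generic} for each $\xi$. This gives
\[
\big|\{(\xi,u):|\xi|\leq2,\ u\in\mathcal K,\ a_N(t+\xi/N,u)\in E\}\big|\geq c\,|E| .
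\]
Since $E$ is closed, the inequality passes to the limit.
\end{proof}

\subsection{Proof of Theorem \ref{main}.}
\begin{proof}
We first show that $\sigma(h_t(a))=a$ for \textit{every} $a$. Put $b=h_t(a)$, and let
\[
F_\epsilon=\{b'\in\CC^g:|b'-b|\leq C\sqrt\epsilon,\ |\sigma(b')-a|\leq\epsilon\},
\]
with $C$ as in Proposition \ref{holder}. By that proposition and part 1 of Proposition \ref{inverse}, almost every $u$ with $|\sigma(H(u))-a|\leq\epsilon$ has $H(u)\in F_\epsilon$. Part 2 of Proposition \ref{inverse} then gives $|\mathcal K\cap H^{-1}(F_\epsilon)|\geq c\epsilon^{2g}$. The map $H$ is dominant by Proposition \ref{coords}, so Lemma \ref{dominant} provides an exponent $A$ with
\begin{equation}\label{thick}
|F_\epsilon|\geq c\,\epsilon^A\qquad\text{for all small }\epsilon .
\end{equation}

In particular $F_\epsilon$ is nonempty, and upper semicontinuity gives $\sigma_i(b)\geq a_i>-\infty$. Suppose that $\sigma_i(b)>a_i$ for some $i$. Then $\sigma_i$ is smaller than $\sigma_i(b)$ by a fixed amount on $F_\epsilon$. By Lemma \ref{thin}, $|F_\epsilon|$ tends to zero faster than any power of $\epsilon$, contradicting \eqref{thick}.

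Thus $h_t$ is injective. It is continuous and proper by Lemma \ref{proper}, so its image is closed. The image is dense by part 1 of Proposition \ref{inverse}. Hence $h_t$ is a homeomorphism.

Part 2 of the theorem was proved in \S3. For part 1, Lemma \ref{sub} now shows that every subsequential limit of $a_N(t,u)$ is $h_t^{-1}(H(u))$. Corollary \ref{generic} gives the stated limit in measure. The functions involved are plurisubharmonic and locally uniformly bounded above, so they converge in $L^1_{loc}$.

For part 3, take any small ball in $\CC^g$ on which the curves are smooth. Fix a basis of cycles, and let $\Pi(b)\in\RR^{2g}$ be the vector of real parts of the periods. The derivatives of $y\,d\lambda$ with respect to $b$ are a basis of the holomorphic differentials. A holomorphic differential with imaginary periods vanishes, so $\Pi$ is a local diffeomorphism.

By Proposition \ref{periods}, the ball is covered by the countably many closed sets $\{\Pi=Mh_t^{-1}\}$, where $M$ is a rational matrix. By Baire's theorem one of them has interior, and its matrix $M$ is then invertible. This gives the formula on a dense open set. Finally, for fixed $a$, the real part of each period is continuous in $t$ and takes values in a countable set. It is therefore locally constant.
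\end{proof}

\begin{remark}
At $t=0$, scaling gives $h_0(ra)=r^{1/n}\cdot h_0(a)$ for $r>0$. So $h_0$ induces a homeomorphism from the tropical sphere of $\cM$ onto the sphere at infinity of the Hitchin base. This is the identification of spheres suggested by Conjecture 1.1 of \cite{KNPS}. That conjecture is itself a statement about Higgs bundles, which we have not considered.
\end{remark}

\section{Discussion and Outlook.}
We have shown that the spectral curves of the $(q,p)$ string equation are parametrized by the tropical points of its Stokes manifold. This parametrization governs both the direct and the inverse monodromy problem at exponential order. Three questions remain.
\begin{itemize}
\item \textit{The cycles.} The $\gamma_i$ in Theorem \ref{main} should form an integral basis, computed by a spectral network. We have proved only that they form a rational one, and the proof gives no rule for drawing them.
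\item \textit{Phases and the constant factor.} The arguments of the $X_i$ should determine the point of the Jacobian. Such a refinement would be the natural input for the connection problem for the $\tau$-function raised in \cite{Hay}.
\item \textit{Other character varieties.} From the cluster structure we used only one torus chart, with regular coordinates and a logarithmic volume form that extends regularly. It is natural to try the same argument for other isomonodromic systems, and on surfaces of higher genus.
\end{itemize}

\appendix
\section{Two estimates of measure.}

\begin{lemma}\label{dominant}
Let $H:\CC^{2g}\to\CC^g$ be a dominant polynomial map, and let $\mathcal K$ be compact. There are $C,\gamma>0$ such that $|\mathcal K\cap H^{-1}(F)|\leq C|F|^\gamma$ for every Borel set $F$.
\end{lemma}

\begin{proof}
Some Jacobian minor $j$, taken with respect to $g$ of the variables, is a nonzero polynomial. The part of $\mathcal K$ where $|j|\leq\epsilon$ has measure $O(\epsilon^c)$. On the rest, fix the other $g$ variables and change variables by $H$. The multiplicity is bounded by B\'ezout's theorem, so this part of $H^{-1}(F)$ has measure $O(\epsilon^{-2}|F|)$. Take $\epsilon=|F|^{1/3}$.
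\end{proof}

\begin{lemma}\label{thin}
Let $f$ be plurisubharmonic on $\CC^g$, with $f(b)>-\infty$, and let $\eta>0$. Then, for every $A$,
\[
\big|\{b':|b'-b|\leq r,\ f(b')\leq f(b)-\eta\}\big|=O(r^A),\qquad r\to0 .
\]
\end{lemma}

\begin{proof}
Let $M(r)$ be the maximum of $f$ on the closed ball of radius $r$ about $b$. It is convex in $\log r$, and decreases to $f(b)$ as $r\to0$. Put $\kappa(r)=M(5r)-M(r)+r$. By convexity,
\[
\frac{M(5r)-M(r)}{\log5}\leq\frac{M(\sqrt r)-f(b)}{\log(1/(5\sqrt r))},
\]
and so $\kappa(r)\log(1/r)\to0$.

H\"ormander's theorem \cite[Theorem 4.4.5]{Hor} bounds $\int_{|\zeta|<1/2}e^{-\psi}$ by a constant, for every plurisubharmonic $\psi<1$ on the unit ball with $\psi(0)=0$. Apply it to $\psi=(f-M(r))/\kappa(r)$, on the ball of radius $4r$ about a point where $M(r)$ is attained. On the set in question, $\psi\leq-\eta/\kappa(r)$. That set therefore has measure at most $Ce^{-\eta/\kappa(r)}$, which is $O(r^A)$ for every $A$.
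\end{proof}

\end{document}
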